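# Flexible closed surfaces in Euclidean three-space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a $C^\infty$ embedded sphere in $\mathbb R^3$ that admits a nontrivial smooth isometric deformation. In every genus we also construct a closed embedded $C^2$ surface that deforms isometrically through pairwise noncongruent shapes. Thus Euler's rigidity conjecture fails for regular surfaces.

## 1. Introduction

A *flex* of a closed surface $M$ is a continuous family of embeddings $X_t:M\to\mathbb R^3$ that induce the same metric and are not all related by Euclidean motions. Euler conjectured that closed surfaces do not flex. Whether a closed surface of class $C^2$ can flex is a classical open problem [Sp, Gh].

The best previous results are as follows.

* Closed convex surfaces are determined by their metrics (Cohn-Vossen, Pogorelov [Po]).
* Flexible closed polyhedra exist (Connelly [Co]). Nash–Kuiper flexibility holds in $C^{1,\alpha}$ for small $\alpha$; see [CHI, In].
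* Smooth closed surfaces can have infinitesimal flexes [CV]. There are isometric noncongruent pairs, even analytic ones [BHS], and uncountable isometric families [ST].
* In November 2026, Ghomi, Qiu, Raffaelli and Zhang [GQRZ] constructed uncountable isometric families of smooth tight surfaces. They leave open whether these surfaces flex, and note that no smooth counterpart of Connelly's example is known.
* Sabitov [S1, S2] studied *sliding* flexes, in which the image stays fixed. He proved Euler's conjecture in this class for genus-zero surfaces of revolution.

**Theorem A.** There are a $C^\infty$ metric on $S^2$, a number $T>0$, and isometric embeddings $X_t:S^2\to\mathbb R^3$, jointly $C^\infty$ in $t$ and the point, such that for $0\le t<t'<T$ no Euclidean motion $A$ satisfies $X_{t'}=A\circ X_t$.

**Theorem B.** Every closed orientable surface $M$ carries a $C^\infty$ metric with isometric embeddings $X_t:M\to\mathbb R^3$, $0\le t<T$, jointly $C^2$ in $t$ and the point, whose images $X_t(M)$ are pairwise noncongruent subsets of $\mathbb R^3$. The embeddings are $C^\infty$ outside two small annuli or discs.

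The flex in Theorem A is a sliding one: spatial distances between points of the surface change, but the image does not. In Theorem B the image changes too. I do not prove that a flex with changing image can be $C^\infty$ everywhere, and the analytic case is not addressed.

**Method.** Our linearised problem has a parallel in Marvan's idea [Ma] of writing two surfaces with equal curvature at parallel normals as a middle surface plus or minus a potential. For variable curvature, the equation for this potential is the linearised isometric embedding equation (§2). Its conservation form rules out uncontrolled first-order terms. We construct such a potential (§3) and bifurcate from it, keeping the asymptotic net fixed by a reparametrisation (§§4–5). This gives a nonrotational embedding of a rotational metric, and hence Theorem A. For Theorem B we flatten the metric near the poles, which forces a planar patch that moves rigidly (§§6–7).

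Borrowed ideas include the symmetry of the linearisation [Iz], badly approximable frequencies [BP], straightening of characteristics in a Nash–Moser scheme [PT], and methods for degenerate Monge–Ampère equations [Bl, SW].

Besides standard elliptic theory, we use two groups of results.

**(H)** [Ha, III.3.3.1]. Let $\mathcal A(z,y)$ be a smooth tame map of tame Fréchet spaces with $\mathcal A(z_0,y_0)=0$. Suppose that near $(z_0,y_0)$
$$D_z\mathcal A\,\mathcal V(z,y)f=f+\mathcal Q(z,y)\{\mathcal A(z,y),f\},$$
where $\mathcal V$ is smooth tame and linear in $f$, and $\mathcal Q$ is smooth tame and bilinear in the braces. Then $\mathcal A=0$ has a smooth solution $z(y)$ near $y_0$ with $z(y_0)=z_0$.

Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame. So is a tame family of inverses of a smooth tame linear family [Ha, Part II].

**(W)** A $C^5$ metric on $S^2$ with $K\ge0$ has a convex $C^{1,1}$ realisation [GL, HZ]. Up to Euclidean motions, it is unique and depends continuously in $C^0$ on the metric in $C^0$ [Po]. On $\{K>0\}$ it is $C^4$, and smooth where the metric is. There it satisfies local $C^{2,\alpha}$ bounds depending only on local bounds for the metric, a local positive lower bound for $K$, and the diameter [Po, He].

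## 2. A scalar equation

Given a metric $g$ on $S^2$ and a function $r>0$ with $|dr|_g<1$, put
$$\hat g=r^{-2}(g-dr^2),\qquad F(r,g)=(K_{\hat g}-1)\,dA_{\hat g}.$$
If $F=0$, there is an isometry $N$ of $(S^2,\hat g)$ onto the unit sphere, and $X=rN$ is an embedding with metric $g$. Conversely, if $X$ is a local isometric immersion that is nowhere tangent to its position vector, then $F(|X|,g)=0$.

Using $\hat g$ throughout, write $w=1/r$, $B[\psi]=\nabla^2\psi+\psi\hat g$ and $\operatorname{cof}B=(\operatorname{tr}B)\hat g-B$.

**Lemma 1.** At every $r$, whether or not it is a solution,
$$D_rF\,\psi=\big[\operatorname{div}(\operatorname{cof}B[w]\,\nabla\psi)+\psi\operatorname{tr}B[w]\big]dA_{\hat g}.$$
In particular, $F$ has order two in $r$, and $D_rF$ is symmetric.

*Proof.* The variation of $\hat g$ is $k=-2w\psi\hat g+dw\otimes d\psi+d\psi\otimes dw$. Hence
$$\delta(K\,dA)=\tfrac12(\operatorname{div}\operatorname{div}k-\Delta\operatorname{tr}k)\,dA=\big[\Delta(w\psi)+\operatorname{div}(\operatorname{cof}\nabla^2w\,\nabla\psi)\big]dA.$$
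Subtract $\delta(dA)=(-2w\psi+\langle\nabla w,\nabla\psi\rangle)\,dA$. ∎

At a solution, $\hat g$ is round, so $\operatorname{cof}B[w]$ is divergence free and
$$D_rF\,\psi=\tfrac12\big(\det B[w+\psi]-\det B[w-\psi]\big)dA_{\hat g}.\tag{1}$$
Thus $\psi$ is in the kernel exactly when the (possibly singular) surfaces with support functions $w\pm\psi$ have equal curvature at parallel normals. This is Marvan's configuration, with middle surface $w$.

## 3. A resonant surface of revolution

Use the coordinates $(\operatorname{sech}x\cos\theta,\operatorname{sech}x\sin\theta,\tanh x)$ on $S^2$, and let $R_t$ be the rotation $\theta\mapsto\theta+t$. We identify densities with functions using the round area form. The $L^2$ norm is $\|\cdot\|$.

Let $Q(x)$ be smooth and even, with $Q=1$ for $|x|\ge1$ and $\|Q-1\|_{L^1}$ small. Let $a,b$ solve $y''=Qy$ with $a(0)=b'(0)=1$ and $a'(0)=b(0)=0$. Then $a>0$, $b'>0$, and
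$$X_Q=(\cos\theta,\sin\theta,b)/a$$
is a smooth star-shaped sphere. Indeed, on each cap $\pm x\ge1$ it is the restriction of a projective map close to the identity. Its radial function is $\ell/a$, where $\ell=\sqrt{1+b^2}$.

Here $dA_{\hat g}=b'\ell^{-3}dx\,d\theta$. Differentiating the 1-homogeneous extension of $U/\ell$ gives
$$\ell B[U/\ell]=\Big(U_{xx}-\frac{b''}{b'}U_x\Big)dx^2+2U_{x\theta}\,dx\,d\theta+\Big(U_{\theta\theta}+U-\frac b{b'}U_x\Big)d\theta^2.$$
For $U=a$ this equals $(Q\,dx^2+d\theta^2)/b'$. Let $c_Q=b'/\ell$, a smooth positive function on $S^2$. Taking $U=b'u$ in (1) gives
$$L_Qu:=c_Q\,D_rF(c_Qu)=(u_{xx}+Qu_{\theta\theta}+Vu)\,dx\,d\theta,$$
$$V=Q'b/b'+2Q-2(Qb/b')^2.$$

For $k\ge2$, substitution shows that
$$\chi''=k^2Q\chi\quad\Longrightarrow\quad f=\chi-\frac{b\chi'}{k^2b'}\ \text{ solves }\ f''+(V-k^2Q)f=0.\tag{2}$$
We have $f(0)=\chi(0)$ and $f'(0)=(1-k^{-2})\chi'(0)$, so (2) is a bijection of solution spaces. The function $fe^{ik\theta}$ is smooth at a pole exactly when $\chi$ decays there.

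**Choice of $Q$.** Put $E=1/\sqrt2$. Then
$$|lE-j|\ge\frac1{5l}\qquad(l\ge1,\ j\in\mathbb Z).\tag{3}$$
Consider smooth even functions $q(y)$ that equal $y^2-E$ on $[-1,1]$, are positive elsewhere, and equal $1$ for large $|y|$.

The bottom of the spectrum of $-\partial_y^2+q$ is negative if $q$ drops quickly to a tiny value after $y=1$ and stays there for a long time, because $\int_{-1}^1q<0$. It is close to $1-E>0$ if $q=y^2-E$ on a long interval and $q\ge1$ beyond it. Fix a convex combination for which it is zero. Then $\chi''=q\chi$ has an even decaying solution.

Set $Q(x)=q(nx)$. On $|x|\le1/n$, the function $V$ is bounded independently of $n$. Fix an integer $n\ge3$ so large that $X_Q$ is as above and $|V|\le n^2/10$ there. Write
$$L=L_Q,\qquad x_0=\sqrt E/n,\qquad H=\{|x|\le x_0\},\qquad d=\operatorname{dist}(\cdot,H).$$
The operator $L$ is hyperbolic inside $H$ and elliptic outside. Fix $\Lambda$ so that $L+\Lambda\partial_\theta^2$ is elliptic on $S^2$.

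**Lemma 2.** For smooth $u$:

(a) $\|d^3\nabla^2u\|+\|d^2\nabla u\|\le C(\|Lu\|+\|u\|)$.

(b) If $u=f(x)e^{ik\theta}$ with $k\in n\mathbb Z$ and $|k|$ large, then $\|u\|\le C\|Lu\|$, with $C$ independent of $k$.

*Proof.* Put $D_u=\|Lu\|+\|u\|$.

(a) Away from $H$ this is the interior elliptic estimate. In a collar $x\ge x_0$ we have $Q\asymp d$. Let $\zeta$ be $x-x_0$ times a cutoff for this collar. Testing the equation with $\zeta^2u$ gives
$$\|\zeta u_x\|+\|\zeta\sqrt Q\,u_\theta\|\le CD_u.$$
So $z=\zeta^2u$ satisfies $\|z_{xx}+Qz_{\theta\theta}\|+\|z_\theta\|\le CD_u$. The claim now follows from the identity
$$\int(z_{xx}+Qz_{\theta\theta})^2=\int\big(z_{xx}^2+2Qz_{x\theta}^2+Q^2z_{\theta\theta}^2-Q''z_\theta^2\big).$$
The other collar is symmetric.

(b) Let $|k|=ln$. The oscillator $-\partial_x^2+k^2(n^2x^2-E)$ has eigenvalues $n^2l(2j+1-lE)$. By (3), their absolute values are at least $n^2/5$.

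Take a cutoff $\zeta(x)$ supported in $|x|<1/n$ and equal to $1$ near $H$, and let $\Omega=\{\zeta\ne1\}$. Apply the spectral bound to $\zeta u$ and absorb $V$. This gives $\|u\|\le C(\|Lu\|+\|u\|_{H^1(\Omega)})$. Since $u=u_\theta/(ik)$, part (a) gives $\|u\|_{H^1(\Omega)}\le CD_u/|k|$. This proves (b). ∎

On each Fourier mode, $L$ differs by a constant from $L+\Lambda\partial_\theta^2$, so it has discrete spectrum there. By (2), mode $n$ contains a kernel element that is even in $x$. By Lemma 2(b), there is a largest multiple $m$ of $n$ with this property.

In each mode the kernel has dimension at most one, since the Wronskian of two regular solutions vanishes at a pole. In mode $0$ it is spanned by the odd function $b/b'$.

Let $\mathcal H$ be the space of $L^2$ functions that are even in $x$ and $2\pi/m$-periodic in $\theta$. The kernel of $L$ in $\mathcal H$ is spanned by a unit vector $v_0=f(x)\cos m\theta$ and by $f(x)\sin m\theta$. Let $\Pi$ be the orthogonal projection onto it. Let $\mathcal D$ be the completion of the smooth elements of $\mathcal H$ in the norm $\|Lu\|+\|u\|$. Working mode by mode, we conclude that
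$$L+\Pi:\mathcal D\to\mathcal H\quad\text{is an isomorphism.}\tag{4}$$

**Two parameters.** Put $Q_s=Q+s_1Q_1+s_2Q_2$, where $Q_1,Q_2$ are smooth, even and supported in $(-1,1)$. We take $Q_1\ge0$ nonzero and vanishing on $H$, and $Q_2=Q$ on $H$. Then
$$\langle(\partial_{s_1}L_{Q_s})v_0,v_0\rangle\ne0\quad\text{at }s=0.\tag{5}$$

To see this, let $\chi_s$ solve $\chi''=m^2Q_s\chi$ with $\chi_s=e^{-mx}$ for $x\ge1$, and let $f_s$ be given by (2). At $s=0$ we have $f'(0)=\chi'(0)=0$. Writing a dot for $\partial_{s_1}$, the Wronskian identity gives
$$\int_0^\infty(m^2Q_1-\dot V)f^2=-\dot f'(0)f(0)=-(1-m^{-2})\dot\chi'(0)\chi(0)=(m^2-1)\int_0^\infty Q_1\chi^2>0.$$

## 4. Two linear lemmas

Let $\Gamma$ be the group generated by $R_{2\pi/m}$, $\theta\mapsto-\theta$ and $x\mapsto-x$. In §§4–5 all data are $\Gamma$-invariant.

**Lemma 3.** Let $\mathcal E=\operatorname{div}(G\nabla\,\cdot)+W$, where $W$ is a smooth function and $G$ is a smooth symmetric tensor vanishing on $H$. If $(G,W)$ is small in $C^3$, then $L+\Pi+\mathcal E$ is invertible on smooth invariant functions. The inverses form a smooth tame family.

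*Proof.* Write $|\mathcal E|_j=\|(G,W)\|_{C^j}$. We have $|G|\le C|\mathcal E|_3d^3$ and $|\nabla G|\le C|\mathcal E|_3d^2$. So Lemma 2(a) gives
$$\|\mathcal Eu\|\le C|\mathcal E|_3\|u\|_{\mathcal D}.$$
By (4), the equation $(L+\Pi+\mathcal E)u=f$ has a unique solution in $\mathcal D$, which is invariant if $f$ is.

Rotations commute with $L+\Pi$ and preserve the condition $G|_H=0$. Thus for smooth $f$, the map $t\mapsto u\circ R_t$ is smooth into $\mathcal D$. Differentiating gives
$$\|\partial_\theta^ju\|_{\mathcal D}\le C\|f\|_{H^j}+C_j\sum_{i=1}^j|\mathcal E|_{i+3}\|\partial_\theta^{j-i}u\|_{\mathcal D}.$$
By induction and interpolation,
$$\|\partial_\theta^ju\|_{\mathcal D}\le C_j\big(\|f\|_{H^j}+|\mathcal E|_{j+3}\|f\|\big).\tag{6}$$

Now use the elliptic equation
$$(L+\mathcal E+\Lambda\partial_\theta^2)u=f-\Pi u+\Lambda\partial_\theta^2u.$$
If all $\partial_\theta^ju$ lie in $H^i$, this equation and its $\theta$-derivatives put them in $H^{i+2}$. So $u$ is smooth. Expansion in spherical harmonics gives
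$$\|\partial_\theta^2u\|_{H^j}\le\delta\|u\|_{H^{j+2}}+C_{j,\delta}\|\partial_\theta^{j+2}u\|.$$
Together with (6) and the tame elliptic estimate, this is a tame estimate for $u$. Continuity in $\mathcal E$ follows from the resolvent identity, and smooth tameness follows from (H). ∎

The next lemma straightens the asymptotic net infinitesimally. Let $A_0$ be the contravariant tensor $\partial_x^2+Q\partial_\theta^2$.

**Lemma 4.** There are tame linear maps assigning to each smooth symmetric contravariant tensor $f$ on $H$ a vector field $\xi$ on $H$, a function $\nu$ on $H$, and a number $\lambda(f)$, such that
$$\mathcal L_\xi A_0+\nu A_0=f-\lambda(f)\,Q\partial_\theta^2,\qquad\lambda(Q\partial_\theta^2)=1.$$
The field $\xi$ need not be tangent to $\partial H$.

*Proof.* Write $\xi=p\partial_x+h\partial_\theta$. The $xx$ component gives $\nu=f^{xx}+2p_x$. The other components become
$$2Qp_x+Q'p-2Qh_\theta=f^{\theta\theta}-Qf^{xx}-\lambda Q,\qquad h_x+Qp_\theta=-f^{x\theta}.$$
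Take $p=P(x)\cos k\theta$ and $h=S(x)\sin k\theta$, with $k\in m\mathbb Z$, $k\geq0$. Let $f_1,f_2$ be the corresponding Fourier coefficients of the right sides. On $[0,x_0]$ put $\omega=\sqrt{-Q}$ and $z=S+i\omega P$. The system becomes
$$z'=ik\omega z+f_2-\frac{if_1}{2\omega}.$$
We impose $\operatorname{Im}z=0$ at $0$ and at $x_0$. Note that $1/\omega$ is integrable.

For $k=0$ we have $S=0$, and the boundary conditions require $\int_0^{x_0}f_1/\omega=0$. This defines $\lambda$.

For $k>0$, put $\alpha=\int_0^{x_0}\omega=\pi E/(4n)$. By (3), $|\sin k\alpha|\ge c/k$. So there is a unique solution, and $|z|\le Ck\|(f_1,f_2)\|_{C^0}$.

To estimate derivatives, write $P=\frac12I_1f_1-kI_2S$, where
$$I_1f=\omega^{-1}\int_x^{x_0}f/\omega,\qquad I_2S=\omega^{-1}\int_x^{x_0}\omega S.$$
The function $\omega$ is $\sqrt{x_0-x}$ times a smooth positive function. The substitution $x'=x_0-t(x_0-x)$ therefore shows that $I_1$ and $\omega^{-2}I_2$ are bounded on each $C^j[0,x_0]$. Since
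$$(I_2S)'=-S+\tfrac12Q'\omega^{-2}I_2S,$$
the operator $I_2$ gains one derivative. Using also $S'=kQP+f_2$, induction gives
$$\|(P,S)\|_{C^j}\le C_j\sum_{i\le j}(1+k)^{j-i+2}\|(f_1,f_2)\|_{C^i}.$$
As $P(0)=0$, uniqueness for ODEs extends $P$ oddly and $S$ evenly to smooth solutions on $[-x_0,x_0]$. Summing over $k$ loses only a fixed number of derivatives. ∎

## 5. Proof of Theorem A

Let $g_s$ and $r_s$ be the metric and radial function of $X_{Q_s}$, and let $c_s=c_{Q_s}$. All three are rotationally invariant, and $F(r_s,g_s)=0$. The source term $e$ in the next statement is needed only in §7.

**Proposition 5.** For $(\varepsilon,e)$ near $(0,0)$ in $\mathbb R\times C^\infty(S^2)^\Gamma$, there are $v\in C^\infty(S^2)^\Gamma$ and $s\in\mathbb R^2$ such that
$$c_sF(r_s+\varepsilon c_sv,\,g_s)=\varepsilon e,\qquad\langle v,v_0\rangle=1.$$
They depend continuously on $(\varepsilon,e)$ and equal $(v_0,0)$ at $(0,0)$.

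*Proof.* Define
$$P(u,s)=c_s\circ D_rF(r_s+c_su,g_s)\circ c_s,\qquad\mathcal N=\int_0^1P(t\varepsilon v,s)v\,dt.$$
Then $\varepsilon\mathcal N=c_sF(r_s+\varepsilon c_sv,g_s)$ and $D_v\mathcal N=P(\varepsilon v,s)=:P$.

Let $A$ be the tensor density of second-order coefficients of $P$. Near $H$ we identify it with a tensor using $dx\,d\theta$. When $\varepsilon=0$, we have $A=A_0+s_2Q\partial_\theta^2$ on $H$.

We add two unknowns: an equivariant map $\Psi:H\to S^2$ near the inclusion, and a function $\mu$ on $H$ near $1$. Consider the smooth tame map
$$\mathcal A(v,s,\Psi,\mu;\varepsilon,e)=\big(\mathcal N-e,\ \langle v,v_0\rangle-1,\ \Phi\big),\qquad\Phi=\mu\Psi^*A-A_0\ \text{ on }H.$$
It vanishes at the base point $(v_0,0,\mathrm{id},1;0,0)$. We verify the hypothesis of (H).

Parametrise variations by $\dot\Psi=d\Psi(\xi)$ and $\dot\mu=\xi\mu+(\nu-\operatorname{div}\xi)\mu$, with divergence taken for $dx\,d\theta$. Then
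$$\dot\Phi=(\mathcal L_\xi+\nu)(A_0+\Phi)+\mu\Psi^*\dot A,$$
where $\dot A$ is linear in $(\dot v,\dot s)$.

Extend $\Psi-\mathrm{id}$, $\mu-1$ and $\Phi$ to $S^2$ by a fixed tame linear equivariant extension operator with support in $|x|<1$. Denote the last extension by $\tilde\Phi$. Put $Ju=(\sqrt\mu\,u)\circ\Psi^{-1}$.

By Lemma 1, $J^*PJ$ is a real symmetric operator with second-order coefficients $\mu\Psi^*A$. Therefore
$$J^*PJ=L+\mathcal E+\operatorname{div}(\tilde\Phi\nabla\,\cdot),$$
where $\mathcal E$ has the form required in Lemma 3 and vanishes at the base point.

Dropping the terms that are explicitly linear in $\Phi$, the linearised system becomes
$$\begin{aligned}(L+\mathcal E)J^{-1}\dot v&=J^*(f_1-D_s\mathcal N\,\dot s),\\ \langle\dot v,v_0\rangle&=f_2,\\ (\mathcal L_\xi+\nu)A_0&=f_3-\mu\Psi^*\dot A.\end{aligned}\tag{7}$$
For $\kappa\in\mathbb R$, set
$$\dot v=J(L+\Pi+\mathcal E)^{-1}\big(J^*(f_1-D_s\mathcal N\,\dot s)+\kappa v_0\big),$$
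and obtain $\xi,\nu$ from Lemma 4. This solves (7) provided
$$\langle J^{-1}\dot v,v_0\rangle=\kappa,\qquad\langle\dot v,v_0\rangle=f_2,\qquad\lambda(f_3-\mu\Psi^*\dot A)=0.$$

These are three linear equations for $(\kappa,\dot s_1,\dot s_2)$. Consider them at the base point with $f=0$. The last one gives $\dot s_2=0$. Pairing the first line of (7) with $v_0$ gives $\dot s_1=0$, by (5). Then $\dot v=\kappa v_0$, so $\kappa=0$.

Hence the $3\times3$ matrix is invertible near the base point, and (7) has a smooth tame solution operator $\mathcal V$. The dropped terms are smooth tame and bilinear in $\Phi$ and $f$. So (H) applies. ∎

Take $e=0$ and a small $\varepsilon\ne0$, and put $r=r_s+\varepsilon c_sv$. By §2, $X=rN$ is a smooth isometric embedding of $g_s$. Since rotations preserve $g_s$, so is
$$X_t=X\circ R_t.$$

The group $\Gamma$ preserves $g_s$ and $r$, so through $N$ it acts by orthogonal symmetries of $X$. It has no common fixed point on $S^2$, so it fixes no nonzero vector. Hence the centroid of every $X_t$ is the origin.

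If $X_{t'}=A\circ X_t$, then $A$ fixes the origin, and so $r\circ R_{t'}=r\circ R_t$. Since $v$ has a nonzero $m$-th Fourier coefficient, $t'-t\in(2\pi/m)\mathbb Z$. This proves Theorem A with $T=2\pi/m$. ∎

## 6. A regularity result for convex surfaces

**Proposition 6.** Let $g$ be a $C^5$ metric on $S^2$ with $K\ge0$. Suppose that near $\{K=0\}$ the metric is smooth and $K^{1/1600}$ is $C^2$. Then its convex realisation $Y$ is $C^2$.

*Proof.* By (W), $Y$ is $C^{1,1}$, and $\nabla^2Y=\mathrm{II}\,\mathbf n$ almost everywhere, where $\mathbf n$ is the inner normal. So it suffices to show that $\mathrm{II}$ has an essential limit at each point where $K=0$.

Choose $u$ with $\Delta u=-1$ near $\{K=0\}$. For large $j$, the metrics $e^{2u/j}g$ have positive curvature $K_j$, equal to $e^{-2u/j}(K+1/j)$ near that set. There, uniformly in $j$,
$$|\nabla\log K_j|\le CK_j^{-1/8},\qquad|\nabla^2\log K_j|\le CK_j^{-1/4}.\tag{8}$$
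Their realisations $Y_j$ converge to $Y$ by (W), and the normals converge by convexity.

Place a point with $K=0$ at the origin, with tangent plane $z=0$ and the surface in $z\ge0$. Scale so that the diameter is less than $1/2$. The contact set $\{z=0\}$ lies in $\{K=0\}$. Near it, the surface is the graph of a convex $C^{1,1}$ function $w\ge0$ with
$$\det D^2w=k:=K(1+|\nabla w|^2)^2.$$
The function $\varphi=k^{1/1600}$ is Lipschitz. Put $S_\tau=\{w<\tau\}$ and $\beta=1/100$. Constants below are independent of the small number $\tau$.

### Case 1: $S_\tau$ has width at least $\tau^\beta$ for arbitrarily small $\tau$

For such $\tau$, we have $|S_\tau|\ge c\tau^{2\beta}$. For $x\in S_\tau$, we have $k\ge ck(x)$ on the convex set $x+c\varphi(x)(S_\tau-x)$. Comparison with a quadratic on its John ellipse gives
$$k(x)\big(\varphi(x)^2|S_\tau|\big)^2\le C\tau^2.$$
Hence $k\le C\tau^{15/8}$ on $S_\tau$. Alexandrov's maximum principle states that
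$$(\tau-w(x))^2\le C\operatorname{dist}(x,\partial S_\tau)\int_{S_\tau}k.$$
So $S_{\tau/2}$ has distance at least $c\tau^{1/8}$ from $\partial S_\tau$. Therefore $|\nabla w|\le C\tau^{7/8}$ on $S_{\tau/2}$.

We now apply Pogorelov's method on $Y_j$ for large $j$, and drop the index. Let $h=\mathrm{II}$ have eigenvalues $\lambda\ge\mu>0$. Put
$$\nu=\mathbf n\cdot e_z,\qquad\delta=\tau/4-z,\qquad a=\tau^{-3/2}.$$
On $\{\delta>0\}$ we have $|\nabla z|\le C\tau^{7/8}$, so $a|\nabla z|^2$ and $a(1-\nu)$ are small. Consider a maximum point on this set of
$$\Theta=\log\lambda+2\log\delta+a(1-\nu)+\tfrac12|Y|^2.$$
Use a principal frame there. As usual, replace $\lambda$ by $h_{11}$, extending the frame by radial parallel transport.

Let $\mathcal P=h^{ij}\nabla_i\nabla_j$, where $h^{ij}$ is the inverse of $h$. The Codazzi equations and $h_{11;22}-h_{22;11}=K(\lambda-\mu)\ge0$ give
$$\mathcal P\log\lambda\ge\frac{(\log K)_{11}}\lambda+\frac{(\log\lambda)_2^2}\mu,\qquad\mathcal Pz=2\nu,$$
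$$\mathcal P(1-\nu)=(\lambda+\mu)\nu+\langle\nabla\log K,\nabla z\rangle,\qquad\mathcal P\tfrac12|Y|^2\ge\frac1\mu-C.$$
The condition $\Theta_2=0$ and the bound $|Y|\le1/2$ give
$$2z_2^2/\delta^2\le(\log\lambda)_2^2+2a^2\mu^2z_2^2+\tfrac12.$$
Substitute these into $\mathcal P\Theta\le0$ and use $1/\mu=\lambda/K$. We obtain
$$\frac\lambda2\Big(a+\frac1K\Big)\le\frac{|\nabla^2\log K|}\lambda+a|\nabla z||\nabla\log K|+\frac C\delta+\frac{C\tau^{7/4}}{\lambda\delta^2}.$$

Suppose $\lambda\ge\tau^{1/2}$. We have $a+K^{-1}\ge a^{3/4}K^{-1/4}$ and $a+K^{-1}\ge a^{7/8}K^{-1/8}$. So by (8), the first two terms on the right can be absorbed, and $\lambda\delta\le C\tau^{3/2}$.

Whether or not $\lambda\ge\tau^{1/2}$, we thus have $\lambda\delta^2\le C\tau^{5/2}$ at the maximum point, and hence on all of $\{\delta>0\}$. Letting $j\to\infty$ gives $|\mathrm{II}|\le C\tau^{1/2}$ almost everywhere on $\{z<\tau/8\}$. So $\mathrm{II}$ has essential limit $0$ at the origin.

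### Case 2: $S_\tau$ has width less than $\tau^\beta$ for all small $\tau$

Fix one small $\tau$. Rotate so that $|x_1|\le\tau^\beta$ on $S_\tau$, and write $t=x_2$. We show that $w$ is $C^2$ near $0$.

*Step 1: both ends of $S_\tau$ carry curvature.* Let $|p|\le\tau^3$ and $\tau/4\le q\le\tau/2$. The minimum of $w-px_1-qt$ on $\overline{S_\tau}$ is at most $-c\tau^2$, because $w\le C|x|^2$. It is therefore attained in $S_{\tau/2}\cap\{t>0\}$. So the gradient image of this set has area at least $\tau^4/2$, and $k\ge\tau^4$ at one of its points. Call the second coordinate of this point $t_+$.

There $\varphi\ge\tau^{1/400}\gg\tau^\beta$, while $\varphi(0)=0$. Hence $t_+\gg\tau^{1/2}$. Define $t_-<0$ in the same way. We get
$$k\ge c\tau^4\quad\text{on }S_\tau\cap\{|t-t_\pm|\le\tau^{1/2}\}.\tag{9}$$
For $t\in[t_-,t_+]$, the slice of $S_\tau$ meets $S_{\tau/2}$. So along it, $w_1$ increases from below $-\tau$ to above $\tau$.

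*Step 2: averages of $1/w_{11}$.* Fix an even mollifier $\psi\ge0$, supported in $[-2,2]$ and positive on $[-1,1]$. Write $\psi_\rho=\rho^{-1}\psi(\cdot/\rho)$. For $|p|\le\tau/2$, put
$$U_\rho(p,t)=\int\psi_\rho(w_1(x_1,t)-p)\,dx_1.$$
Integration by parts, justified by mollifying $w$, gives
$$\partial_t^2U_\rho=-\int\psi_\rho''(w_1-p)\,k\,dx_1.\tag{10}$$

Let $\gamma=\beta/50$, $\rho_j=2^{-j}\rho_0$ and $h_j=\rho_j^{1-\gamma}$, where $h_0=\tau^3$. Let $\mathcal R_0=[-\tau/2,\tau/2]\times[t_-,t_+]$. Obtain $\mathcal R_{j+1}$ from $\mathcal R_j$ by moving each $p$-endpoint inward by $2h_j$ and each $t$-endpoint inward by $h_j^{1/3}$. The total displacements are $O(\tau^3)$ and $O(\tau)$. So the $t$-endpoints stay in the zones (9), and $\bigcap\mathcal R_j$ is a neighbourhood of $0$.

We have $U_{\rho_0}\le M:=C\tau^\beta/\rho_0$. We claim that $U_{\rho_j}\le2M$ on $\mathcal R_j$ implies
$$|U_{\rho_{j+1}}-U_{\rho_j}|\le CM\rho_j^\gamma\quad\text{on }\mathcal R_{j+1}.\tag{11}$$
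For small $\tau$ these increments sum to less than $M$. So the claim gives (11) for all $j$ by induction.

*Step 3: proof of the claim.* Write $h=h_j$ and fix $p_*$ in the $p$-range of $\mathcal R_{j+1}$. By hypothesis, an interval of length $l\ge\rho_j$ in the $p$-range of $\mathcal R_j$ has preimage under $w_1(\cdot,t)$ of length at most $CMl$. In particular, $\{|w_1-p_*|\le2h\}$ has length at most $CMh\le Ch^{\beta/4}$.

Since $\varphi$ is Lipschitz, any two values $k,k'$ on this interval satisfy $|k-k'|\le Ch^{\beta/8}(k'+h^2)$. Average $k$ with the weight $\psi_h(w_1-p_*)$, and approximate the resulting continuous function of $t$ uniformly. This gives a smooth $\bar k(t)>0$ such that
$$|k-\bar k|\le Ch^{\beta/8}(\bar k+h^2)$$
on these intervals, and $\bar k\ge c\tau^4$ in the zones (9).

Put $\mathcal P=\partial_t^2+\bar k\partial_p^2$, and let $\rho$ be $\rho_j$ or $\rho_{j+1}$. On the rectangle $\mathcal R_j\cap\{|p-p_*|\le h\}$, we have $U_\rho\le CM$ and, by (10),
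$$|\mathcal PU_\rho|\le CMh^{\beta/8}\rho^{-2}(\bar k+h^2).$$
Let $\bar U$ solve $\mathcal P\bar U=0$ with the boundary values of $U_\rho$. The barrier $(p-p_*)^2+h^2t^2$ gives
$$|U_\rho-\bar U|\le CMh^{2+\beta/8}\rho^{-2}\le CM\rho^\gamma.$$

Take a cutoff $\zeta$ in this rectangle that equals $1$ for $|p-p_*|\le h/2$ and $t$ in the range of $\mathcal R_{j+1}$. We can arrange $\zeta_p^2+|\zeta_{pp}|\le Ch^{-2}$ and $\zeta_t^2+|\zeta_{tt}|\le Ch^{-2/3}$. The $t$-derivatives are supported in the zones (9), where $h^{-2/3}\le C\bar kh^{-2}$. Since $\mathcal P\bar U_p=0$,
$$\mathcal P(\zeta^2\bar U_p^2)\ge-C\bar kh^{-2}\bar U_p^2,\qquad\mathcal P(\bar U^2)\ge2\bar k\bar U_p^2.$$
The maximum principle for $\zeta^2\bar U_p^2+Ch^{-2}\bar U^2$ gives $|\bar U_p|\le CM/h$ where $\zeta=1$. Thus
$$|U_\rho(p,t)-U_\rho(p_*,t)|\le CM\rho^\gamma\quad\text{for }|p-p_*|\le2\rho_j,\ (p_*,t)\in\mathcal R_{j+1}.\tag{12}$$
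As $U_{\rho_j}*\psi_{\rho_{j+1}}=U_{\rho_{j+1}}*\psi_{\rho_j}$, this proves (11).

*Step 4: conclusion.* Constants may now depend on $\tau$. By (11) and (12), $U_{\rho_j}$ converges near $0$ to a continuous function $U$ that is $C^\gamma$ in $p$. So $w_1(\cdot,t)$ has an inverse $y(\cdot,t)$ with $y_p=U$. Also $U\ge c>0$, because $w$ is $C^{1,1}$.

The map $(x_1,t)\mapsto(w_1,t)$ is therefore bi-Lipschitz, and the partial Legendre transform gives $y_{tt}+(kU)_p=0$. For $y_\rho=y*\psi_\rho$, with convolution in $p$, we get
$$|\partial_t^2y_\rho|\le C\rho^{\gamma-1},\qquad|y_\rho-y_{2\rho}|\le C\rho^{1+\gamma}.$$
Interpolation gives $|\partial_t(y_\rho-y_{2\rho})|\le C\rho^\gamma$. Hence $y$ is $C^1$, and so is $w_1$, with $w_{11}>0$. Finally, $w_{22}=(k+w_{12}^2)/w_{11}$ is continuous. ∎

## 7. Proof of Theorem B

Let $\Gamma'\subset\Gamma$ be the stabiliser of the north pole. Fix a polar disc $D\subset\{x>1\}$ so small that the Dirichlet problem for $L$ on $D$ is uniquely solvable. Fix $0<\alpha<1$.

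**Step 1: convex caps.** Let $\mathcal K$ be a small closed ball about $(r_0|_{\partial D},0)$ in $C^{6,\alpha}(\partial D)^{\Gamma'}\times\mathbb R^2$. It is convex, and compact in the $C^0$ topology.

By the inverse function theorem, for small $s$ the map $r\mapsto(F(r,g_s),r|_{\partial D})$ is injective on a fixed $C^{6,\alpha}(\bar D)$-ball about $r_0$. If $\mathcal K$ is small enough, each $(\phi,s)\in\mathcal K$ determines a solution of
$$F(\bar r,g_s)=0,\qquad\bar r|_{\partial D}=\phi,$$
in the concentric ball of half the radius. This solution is smooth inside $D$. By §2, it defines an equivariant isometric embedding of $(\bar D,g_s)$ that is $C^{6,\alpha}$-close to $X_Q$.

The cap $X_Q|_D$ is part of an ellipsoid surrounding the origin. Using a fixed equivariant linear extension operator, extend the new cap to a closed strictly convex surface $Y=Y[\phi,s]$ that is $C^{6,\alpha}$-close to this ellipsoid.

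Now fix $\varepsilon\ne0$ so small that the solution of Proposition 5 with $e=0$ has $(r|_{\partial D},s)$ in the interior of $\mathcal K$ and $r|_D$ in the interior of the injectivity ball. For small $e$, write $r[e]$ and $s[e]$ for the radial function and parameter given by that proposition.

**Step 2: flattening the metric.** Near the north pole, $X_{Q_s}$ is a concave radial graph $z=Z_s(\varrho)$. Choose a smooth nondecreasing function $\eta(t)$ that vanishes for $t\le1/2$, equals $e^{-1/(t-1/2)}$ just after $1/2$, and equals $1$ for $t\ge1$. For small $\kappa$, replace $Z_s'(\varrho)$ by $\eta(\varrho/\kappa)Z_s'(\varrho)$, keeping $Z_s$ unchanged for $\varrho\ge\kappa$.

The resulting smooth rotational metric $g_s^\kappa$ is flat for $\varrho\le\kappa/2$ and positively curved on the rest of $D$. It converges uniformly to $g_s$ as $\kappa\to0$. Just outside the flat disc, its curvature is $\eta(\varrho/\kappa)^2(\varrho-\kappa/2)^{-2}$ times a smooth positive function. So all positive powers of the curvature are smooth.

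Make the same replacement in the metric of $Y$, and let $Y^\kappa$ be its convex realisation. By Proposition 6, $Y^\kappa$ is $C^2$.

By (W) and compactness of $\mathcal K$, we have $Y^\kappa\to Y$ in $C^0$ modulo motions, uniformly on $\mathcal K$. Position $Y^\kappa$ to minimise its $L^2$ distance from $Y$. For small $\kappa$ this position is unique. Hence $Y^\kappa$ is $\Gamma'$-equivariant and depends continuously on $(\phi,s)$.

Put $\Delta_\kappa=|Y^\kappa|-|Y|$. Away from the pole, $|Y^\kappa|^2/2$ and $|Y|^2/2$ solve the same Darboux equation
$$\det(\nabla^2u-g)=K(2u-|\nabla u|^2)\det g.$$
Its coefficients are bounded in $C^{4,\alpha}$, and locally in $C^\infty$ inside $D$. By (W) it is uniformly elliptic at both solutions. Schauder estimates show that, uniformly on $\mathcal K$ as $\kappa\to0$:

* $\Delta_\kappa\to0$ in $C^{6,\alpha}$ on compact subsets of $\bar D$ avoiding the pole;
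* $\Delta_\kappa\to0$ in $C^\infty$ on compact subsets of $D$ avoiding the pole.

**Step 3: matching.** Fix a radial cutoff $\zeta$ that equals $0$ near the pole and $1$ near $\partial D$. Put
$$\tilde r=\bar r+\zeta\Delta_\kappa,\qquad e=\varepsilon^{-1}c_sF(\tilde r,g_s).$$
Then $e$ is supported in a fixed compact annulus inside $D$. Extend it $\Gamma$-invariantly to $S^2$, by zero outside the two polar discs. By Step 2, $e\to0$ in $C^\infty$ uniformly on $\mathcal K$.

So for small $\kappa$, the map
$$(\phi,s)\longmapsto\big((r[e]-\Delta_\kappa)|_{\partial D},\ s[e]\big)$$
sends $\mathcal K$ into itself. It is continuous in the $C^0$ topology, by the uniqueness statements and uniform bounds above. Schauder's theorem gives a fixed point.

At the fixed point, $\tilde r$ and $r[e]$ satisfy the same equation on $D$ and have the same boundary values. Hence they coincide, and $r[e]=|Y^\kappa|$ near $\partial D$.

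Let $r$ equal $|Y^\kappa|$ on $D$, its reflection on the southern disc, and $r[e]$ elsewhere. Let $g$ be $g_s$ flattened at both poles. Then $r^{-2}(g-dr^2)$ is locally isometric to the unit sphere through $C^2$ charts. On $D$, such a chart is $Y^\kappa/|Y^\kappa|$.

Since $S^2$ is compact and simply connected, the developing map $N$ is a $C^2$ diffeomorphism. So $X=rN$ is a $C^2$ isometric embedding of the smooth rotational metric $g$. It is smooth outside the two closed flat discs. Outside the polar discs, $r$ has a nonzero $m$-th Fourier coefficient, because $v$ is close to $v_0$.

**Step 4: a planar patch.** Consider the contact set of $Y^\kappa$ with its tangent plane at the north pole. If it were a single point, every neighbourhood of the pole would have a Gauss image of positive area. This contradicts $K=0$ near the pole.

The contact set is convex and invariant under a rotation of order $m\ge3$. It therefore contains a neighbourhood of the pole. Thus $X$ maps a small polar disc $D_0$ isometrically onto a planar disc. On $D_0$ we have
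$$X\circ R_t=\hat R_t\circ X,$$
where $\hat R_t$ is a rotation about the normal line at the pole. This line passes through the origin.

**Step 5: the flex.** Inside a small ball that meets the surface only in $X(D_0)$, replace a smaller concentric disc by a smooth embedded surface of the desired genus, planar near its boundary. Call the resulting closed surface $M$.

Choose the new piece so that $M$ has no nontrivial intrinsic isometry. For example, include a small sharp bump on which the curvature has its unique global maximum, with a Taylor expansion there that has no orthogonal symmetry.

Define $X_t=X\circ R_t$ on the old part of $M$, and let $X_t$ move the new piece rigidly by $\hat R_t$. By Step 4, these definitions agree near the common boundary. So the $X_t$ form a $C^2$ family of embeddings inducing one smooth metric.

Suppose a Euclidean motion $A$ maps $X_t(M)$ onto $X_{t'}(M)$. Then $X_{t'}^{-1}\circ A\circ X_t$ is an isometry of $M$, so it is the identity. Restricting to the nonplanar new piece gives $A=\hat R_{t'-t}$, which fixes the origin. Restricting to the old part then gives $r\circ R_t=r\circ R_{t'}$. Hence $t'-t\in(2\pi/m)\mathbb Z$. This proves Theorem B with $T=2\pi/m$. ∎
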